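# Finite generation of the Johnson filtrations: a short proof with no stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Church and Putman proved that the $k$th terms of the lower central series and Johnson filtrations of the Torelli groups $\mathcal I_g^b$ and $\mathrm{IA}_n$ are finitely generated when $g,n\ge 6k-4$. We give a short elementary proof that works for all $k$ as soon as $g,n\ge4$. The new ingredient is a fact about arbitrary groups: if the commutator subgroup is finitely generated, then so is every later term of the lower central series.

## 1. Introduction

Write $\gamma_1G=G$ and $\gamma_{k+1}G=[\gamma_kG,G]$, with $[a,b]=aba^{-1}b^{-1}$. Let $\mathrm{Mod}_g^b$ be the mapping class group of an oriented surface $\Sigma_g^b$ of genus $g$ with $b\in\{0,1\}$ boundary components. The Torelli groups $\mathcal I_g^b\le \mathrm{Mod}_g^b$ and $\mathrm{IA}_n\le\mathrm{Aut}(F_n)$ are the kernels of the actions on first integral homology.

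**Theorem A.** *Let $G=\mathcal I_g^b$ with $g\ge4$, or $G=\mathrm{IA}_n$ with $n\ge4$. For every $k\ge1$, every subgroup of $G$ containing $\gamma_kG$ is finitely generated.*

The $k$th term of the Johnson filtration contains $\gamma_kG$, so all terms of that filtration are finitely generated. The passage from $k=2$ to all $k$ uses nothing about Torelli groups.

**Theorem B.** *Let $G$ be any group and let $k\ge2$. If $\gamma_kG$ is finitely generated, then so is $\gamma_{k+1}G$.*

Free groups show that Theorem B fails for $k=1$.

### Previous results

The conclusion of Theorem A was known in the following ranges.

| Source | $k$ | $\mathcal I_g^b$ | $\mathrm{IA}_n$ |
|---|---|---|---|
| Johnson [J2], Magnus [Ma] | $1$ | $g\ge3$ | all $n$ |
| Ershov–He [EH] | $2$ | $g\ge12$ | $n\ge4$ |
| Church–Putman [CP2] | $\ge2$ | $g\ge6k-4$ | $n\ge6k-4$ |
| Church–Ershov–Putman [CEP] | $2$ | $g\ge4$ | $n\ge4$ |
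| Church–Ershov–Putman [CEP] | $\ge3$ | $g\ge2k-1$ | $n\ge4k-3$ |

For the Johnson filtration of $\mathrm{IA}_n$, [CEP] also obtains the range $n\ge2k+3$. Ershov and Franz [EF] made the case $k=2$ effective. See [Ku] for a recent survey.

### What is new, and what is simpler

To my knowledge, Theorem B is new, as is any range in Theorem A that does not depend on $k$.

The proofs in [CP2] and [CEP] return to the geometry at each level $k$. They index subgroups by subsets of $\{1,\dots,n\}$ and control the supports of $k$-fold commutators. They then prove that a graph of commuting subgroups, depending on $k$, is connected, and apply a Zariski density argument to $\gamma_kG/\gamma_{k+1}G$. The growth of the supports is what produces a stable range.

We replace this whole inductive step by one inequality (§3). The commutator $[a^m,b^m]$ shifts a height function by a multiple of $m^2$, while each of its $4m$ letters shifts it by only a bounded amount.

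Only the case $k=2$ remains (§§4–5). Here we follow the short argument of [CEP, §3], which builds on [EH], with its algebraic geometry replaced by the fact that a product of nonzero polynomials is nonzero.

Thus the proof of Theorem A needs no indexed families of subgroups, Lie algebras or algebraic groups. It does not need the bounded-support generating sets of [CP1]. Its inputs are the classical facts stated in §5. Like the earlier proofs, it uses the Bieri–Neumann–Strebel criterion, and the appendix proves the form we need.

Church and Putman also prove an abstract structure theorem. In §6, which is not needed for Theorem A, we recover it with a range independent of $k$.

## 2. Heights

Let $K$ be a group with a finite generating set $S$. Its Cayley graph joins $x$ to $xs^{\pm1}$ for $s\in S$, and $K$ acts on this graph by left translation.

Let $\chi\colon K\to\mathbb R$ be a *character*, that is, a homomorphism. The *height* of a path is the maximum of $\chi$ on its vertices. Put
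$$h(x)=\inf\{\text{heights of paths from $1$ to $x$}\}\in[0,\infty).$$
Call $\chi$ **tame** if $h$ is bounded on $\ker\chi$.

Changing $S$ changes $h$ by a bounded amount, since each old edge can be replaced by a translate of one of finitely many new paths. So tameness does not depend on $S$. Up to sign, tameness of a nonzero character is membership in the invariant of [BNS], and $h$ is closely related to Brown's valuations [Br].

**Criterion** (Bieri–Neumann–Strebel; proved in the appendix). *Let $K$ be finitely generated and let $[K,K]\le N\le K$. If every nonzero character of $K$ that vanishes on $N$ is tame, then $N$ is finitely generated.*

We need two properties of $h$.

**Lemma 1.**

1. *If $\alpha\in\mathrm{Aut}(K)$ and $\chi\circ\alpha=\chi$, there is a constant $C\ge 0$ with $h(\alpha(x))\le h(x)+C$ for all $x\in K$.*
2. *If $x\in\ker\chi$ and $z\in K$, then $h(zxz^{-1})\le\max\{h(z),\,h(x)+\chi(z)\}$.*

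*Proof.* (1) For each $s\in S^{\pm1}$, fix a path from $1$ to $\alpha(s)$. Let $C$ be the largest height of these paths. Given a path from $1$ to $x$, apply $\alpha$ to its vertices. This does not change their $\chi$-values. Joining consecutive images by translates of the fixed paths adds at most $C$ to the height.

(2) Let $p$ be a path from $1$ to $z$, and $q$ a path from $1$ to $x$. Follow $p$ to $z$, then $zq$ to $zx$, and then $(zxz^{-1})p$ backwards to $zxz^{-1}$. The second piece has height $\chi(z)$ plus the height of $q$. The third has the same height as $p$, because $\chi(zxz^{-1})=0$. ∎

## 3. Proof of Theorem B

Put $K=\gamma_kG$ and $N=\gamma_{k+1}G$. Let $\chi$ be a nonzero character of $K$ that vanishes on $N$. By the Criterion, it suffices to show that $\chi$ is tame.

Since $k\ge2$, the group $K$ is generated by commutators of elements of $G$. So there are $a,b\in G$ with $[a,b]\in K$ and $\chi([a,b])\ne0$. Exchanging $a$ and $b$ if necessary, we have $\chi([a,b])=-\delta<0$.

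Since $K/N$ is central in $G/N$, conjugation by $G$ preserves $\chi$. Choose one constant $C$ for which Lemma 1(1) holds for conjugation by each of $a^{\pm1},b^{\pm1}$. Fix an integer $m>4C/\delta$ and put
$$z=[a^m,b^m].$$
As $[a,b]$ is central modulo $N$, we have $z\equiv[a,b]^{m^2}\pmod N$. Hence $z\in K$ and $\chi(z)=-\delta m^2$.

Let $x\in\ker\chi$. We recover $x$ from $zxz^{-1}$ by $4m$ conjugations by $a^{\pm1},b^{\pm1}$. The two parts of Lemma 1 therefore give
$$h(x)\ \le\ h(zxz^{-1})+4mC\ \le\ \max\{\,h(z)+4mC,\ \ h(x)-\delta m^2+4mC\,\}.$$
By the choice of $m$, the second entry of the maximum is smaller than $h(x)$. Hence $h(x)\le h(z)+4mC$. This bound does not depend on $x$, so $\chi$ is tame. ∎

## 4. The commutator subgroup

The *commuting graph* of a subset of a group has that subset as its vertex set, with an edge between any two distinct elements that commute. The next lemma is a special case of [KMM, Lemma 1.9] and goes back to [MV].

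**Lemma 2.** *Let $S$ be a finite generating set of $G$ whose commuting graph is connected. If a character $\chi$ is nonzero on every element of $S$, then $\chi$ is tame.*

*Proof.* After inverting some generators, we may assume $\chi(s)<0$ for all $s\in S$. Let $X$ be the subgraph of the Cayley graph spanned by the vertices with $\chi\le0$. For $x\in G$ and $s\in S$, the ray $x,xs,xs^2,\dots$ eventually stays in one component $X(x,s)$ of $X$.

If $s,t\in S$ commute and $m$ is large, then $xs^m$ and $xt^m$ are both joined to $xs^mt^m$ by descending paths in $X$. Thus $X(x,s)=X(x,t)$. As the commuting graph is connected, $X(x,s)$ does not depend on $s$. Since $X(xs,s)=X(x,s)$ and $S$ generates $G$, it does not depend on $x$ either.

Every vertex $x$ of $X$ lies in $X(x,s)$. So $X$ is connected, and $h=0$ on $\ker\chi$. ∎

**Proposition 3.** *Let $G$ be a finitely generated normal subgroup of a group $\Gamma=\langle T\rangle$. Suppose that:*

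- *(a) $G$ is generated by a single $\Gamma$-conjugacy class $\mathcal C$;*
- *(b) there is a nonempty $\mathcal D\subseteq\mathcal C$ with connected commuting graph such that each $t\in T$ commutes with some element of $\mathcal D$;*
- *(c) each $t\in T$ acts unipotently on $H_1(G;\mathbb R)$.*

*Then $[G,G]$ is finitely generated.*

*Proof.* The group $\Gamma$ acts on the commuting graph of $\mathcal C$ by conjugation. Each $t\in T$ fixes a vertex of the component containing $\mathcal D$, so $\Gamma$ preserves that component. The action is transitive on vertices, so the graph is connected. (This is the method of [Pu].) Choose a finite subset of $\mathcal C$ that generates $G$, and enlarge it to a finite set $S\subseteq\mathcal C$ with connected commuting graph.

Let $\chi$ be a nonzero character of $G$. By (a), for each $s\in S$ there is $f_s\in\Gamma$ with $\chi(f_ssf_s^{-1})\ne0$. By concatenating words for the $f_s$, we find $t_1,\dots,t_\ell\in T$, with repetitions allowed, such that every $f_s$ is a value of
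$$f(\mathbf m)=t_1^{m_1}\cdots t_\ell^{m_\ell},\qquad \mathbf m\in\mathbb Z^\ell .$$

For a unipotent operator $u$, the power $u^m=\sum_j\binom mj(u-1)^j$ is polynomial in $m\in\mathbb Z$. So by (c), each function
$$P_s(\mathbf m)=\chi\big(f(\mathbf m)\,s\,f(\mathbf m)^{-1}\big)$$
is a polynomial in $\mathbf m$. It is nonzero by the choice of $f_s$. Hence $\prod_{s\in S}P_s$ is nonzero at some $\mathbf m\in\mathbb Z^\ell$.

Lemma 2, applied to the generating set $f(\mathbf m)Sf(\mathbf m)^{-1}$, shows that $\chi$ is tame. The Criterion finishes the proof. ∎

## 5. Proof of Theorem A

We check the hypotheses of Proposition 3 for the two families.

### The group $\mathrm{IA}_n$ for $n\ge4$

Let $x_1,\dots,x_n$ be a basis of $F_n$, and put $V=H_1(F_n;\mathbb R)$. Let $\Gamma\le\mathrm{Aut}(F_n)$ be the index-two subgroup acting on $V$ with determinant $1$. In the formulas below, $i\ne j$ and the other basis elements are fixed. Let $C_{ij}$ be the automorphism $x_i\mapsto x_jx_ix_j^{-1}$. We use three standard facts.

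- $\Gamma$ is generated by the set $T$ of Nielsen maps $x_i\mapsto x_ix_j$ and $x_i\mapsto x_jx_i$ (Nielsen; see [Ge]).
- $\mathrm{IA}_n$ is finitely generated and is the normal closure of $C_{12}$ in $\mathrm{Aut}(F_n)$ [Ma].
- $H_1(\mathrm{IA}_n;\mathbb R)\cong\mathrm{Hom}(V,\bigwedge^2V)$, equivariantly (Formanek, Cohen–Pakianathan, Farb, Kawazumi; see [Ka] and [Ku, §2.3]).

Let $\mathcal C$ be the $\mathrm{Aut}(F_n)$-conjugacy class of $C_{12}$. It is a single $\Gamma$-class, because $C_{12}$ commutes with $x_3\mapsto x_3^{-1}$. This gives (a).

Let $\mathcal D\subseteq\mathcal C$ consist of all the $C_{ij}$. Those with the same second index commute. If $j\ne j'$, we can choose $i,i'$ so that $i,j,i',j'$ are distinct, and then $C_{ij}$ commutes with $C_{i'j'}$. So the commuting graph of $\mathcal D$ is connected. A Nielsen map involves only two indices, so it commutes with a $C_{ij}$ on two other indices. This gives (b).

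Nielsen maps act unipotently on $V$, hence on $\mathrm{Hom}(V,\bigwedge^2V)$. This gives (c).

### The group $\mathcal I_g^1$ for $g\ge4$

Put $\Gamma=\mathrm{Mod}_g^1$ and $V=H_1(\Sigma_g^1;\mathbb R)$. A *genus-one bounding pair map* is a product $T_xT_y^{-1}$ of Dehn twists, where $x$ and $y$ are nonseparating curves forming the boundary of an embedded two-holed torus. These maps form a single conjugacy class $\mathcal C$, by the change of coordinates principle [FM, §1.3]. Again we use three standard facts.

- $\Gamma$ is generated by the set $T$ of Dehn twists about the Humphries curves $c_0,\dots,c_{2g}$. Here $c_i$ meets $c_{i+1}$ once for $1\le i<2g$, the curve $c_0$ meets $c_4$ once, and all other pairs are disjoint [FM, §4.4 and Theorem 5.3].
- $\mathcal I_g^1$ is generated by $\mathcal C$ [J1] and is finitely generated [J2].
- $H_1(\mathcal I_g^1;\mathbb R)\cong\bigwedge^3V$, equivariantly [J3].

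The second fact gives (a). The third gives (c), because Dehn twists act unipotently on $V$.

For (b), take thin regular neighbourhoods of $c_1\cup c_2\cup c_3$ and of $c_6\cup c_7\cup c_8$. They are disjoint two-holed tori. Their boundary curves are nonseparating, since they have the nonzero homology classes $\pm[c_1]\pm[c_3]$ and $\pm[c_6]\pm[c_8]$. So they define commuting elements $\varphi,\psi\in\mathcal C$.

Every $c_i$ other than $c_4$ misses the boundary of the first neighbourhood, so its twist commutes with $\varphi$. The curve $c_4$ misses the second neighbourhood, so its twist commutes with $\psi$. Thus $\mathcal D=\{\varphi,\psi\}$ satisfies (b).

### Conclusion

Let $G$ be $\mathrm{IA}_n$ or $\mathcal I_g^1$. By Proposition 3, $\gamma_2G$ is finitely generated. By Theorem B and induction, so is every $\gamma_kG$. Capping the boundary maps $\mathcal I_g^1$ onto $\mathcal I_g^0$, and hence maps $\gamma_k\mathcal I_g^1$ onto $\gamma_k\mathcal I_g^0$. So the same holds for $G=\mathcal I_g^0$.

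Finally, suppose $\gamma_kG\le H\le G$. Then $H/\gamma_kG$ is a subgroup of a finitely generated nilpotent group, so it is finitely generated. Hence $H$ is finitely generated. ∎

**Remark.** The last paragraph and Theorem B show that, for any finitely generated $G$, either all the groups $\gamma_kG$ with $k\ge2$ are finitely generated or none is. For $\mathcal I_3^b$ and $\mathrm{IA}_3$, the question for every $k\ge2$ therefore reduces to $k=2$. We do not settle those cases.

## 6. The Church–Putman structure theorem

Write $[n]=\{1,\dots,n\}$ and let $1\le d\le n$. The hypotheses of [CP2, Theorems E and E′] provide a group $G$, called $G_n$ there, and subgroups $G_I$ for $I\subseteq[n]$. These satisfy $G_I\le G_J$ for $I\subseteq J$, together with the following conditions.

1. The $G_I$ with $|I|=d$ generate $G$, and $G_{[d]}$ is finitely generated.
2. If $I\cap J=\emptyset$, then some conjugate of $G_I$ commutes with $G_J$.
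3. A lattice $\Lambda\le\mathcal G(\mathbb R)$ acts on $G$ by outer automorphisms, where $\mathcal G$ is a connected semisimple real algebraic group without compact factors. The action on $H_1(G;\mathbb R)$ extends to an algebraic representation of $\mathcal G$. Whenever $|I|=|J|$, some element of $\Lambda$ carries $G_I$ to a conjugate of $G_J$.

By (1) and (3), every $G_I$ with $|I|=d$ is finitely generated, and hence so is $G$. This is the case $k=1$ of their theorem.

**Theorem C.** *Assume (1)–(3) and one of the following:*

- *(i) $n\ge3d$;*
- *(ii) $n\ge3d-1$, $d\ge2$, and $G_{[d]}$ commutes with $G_J$ for every $d$-element set $J$ disjoint from $[d]$.*

*Then $\gamma_kG$ is finitely generated for every $k\ge2$.*

The corresponding ranges in [CP2] are $n\ge(2k-1)d$ and $n\ge(2k-1)d-1$.

*Proof.* By Theorem B we need only treat $k=2$. For this we follow [CP2].

Form a graph $Y$ whose vertices are the pairs $(I,x)$ with $|I|=d$ and $x\in G$. Label $(I,x)$ by the subgroup $xG_Ix^{-1}$, and join two distinct vertices when their labels commute. The group $G$ acts on $Y$ by left multiplication on $x$. We first show that $Y$ is connected.

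Let $v=([d],1)$, and let $s\in G_J$ with $|J|=d$. Suppose some $d$-element set $I$ misses $[d]\cup J$. Then a conjugate of $G_I$ commutes with $G_{[d]\cup J}$, which gives a common neighbour of $v$ and $sv$. If there is no such $I$, we are in case (ii) and $J\cap[d]=\emptyset$. Then $v$ and $sv$ have the same label, and $(J,1)$ is a common neighbour. So by (1), $G$ preserves the component of $v$.

Whether $(I,x)$ lies in that component therefore depends only on $I$. By (2), the answer is the same for disjoint sets. Since $n\ge2d+1$, any two $d$-element sets differing in one element are both disjoint from a third. Hence $Y$ is connected.

Choose a finite connected subgraph containing all the vertices $(I,1)$, and let $A_1,\dots,A_r$ be its labels, so $r\ge2$. Let $\chi$ be a nonzero character of $G$. By (1), it is nonzero on some $G_J$ with $|J|=d$. For each $i$, consider those $\lambda\in\mathcal G$ for which $\chi\circ\lambda$ is nonzero on the image of $A_i$ in $H_1(G;\mathbb R)$. They form a Zariski-open set, which is nonempty by (3).

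The variety $\mathcal G$ is irreducible, and $\Lambda$ is Zariski dense in it by Borel's density theorem [Bo]. So some element of $\Lambda$ lies in all $r$ open sets. It is represented by an automorphism $\alpha$ of $G$ such that $\chi$ is nonzero on every $\alpha(A_i)$.

Each $\alpha(A_i)$ has a finite generating set on which $\chi$ never vanishes: take any finite generating set and multiply its members in $\ker\chi$ by a member outside $\ker\chi$. The union of these sets generates $G$ and has connected commuting graph. So $\chi$ is tame by Lemma 2, and the Criterion applies. ∎

## Appendix. Proof of the Criterion

This is one direction of [BNS, Theorem B1]. We adapt the argument of Bieri and Strebel; see [St, §A4] and [EF, §2.2].

Let $S=S^{-1}$ be a finite generating set of $K$. Let $\pi\colon K\to\mathbb Z^r\subset\mathbb R^r$ be the projection onto $K/N$ modulo its torsion. If $r=0$, then $N$ has finite index and we are done. Otherwise, for each unit vector $v\in\mathbb R^r$, the character $\chi_v(x)=\langle v,\pi(x)\rangle$ is nonzero and vanishes on $N$, so it is tame.

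**Step 1: detours.** *If $s,t\in S$ and $\chi_v(s),\chi_v(t)\le0$, then some path from $s$ to $t$ has $\chi_v<0$ at all its interior vertices.*

Choose $u\in S$ with $\chi_v(u)<0$. The function $h$ for $\chi_v$ is bounded on $\ker\chi_v$. By appending two edges, we see that it is also bounded on the coset $(\ker\chi_v)s^{-1}t$. This coset contains $(su^m)^{-1}tu^m$ for every $m$, and $\chi_v(su^m)\to-\infty$. So for large $m$ there is a path of negative height from $su^m$ to $tu^m$. Precede it by $s,su,\dots,su^m$ and follow it by $tu^m,\dots,tu,t$.

**Step 2: uniformity.** For fixed $s,t$, the unit vectors allowed in Step 1 form a compact set. A detour for $v$ also works, with a uniform margin, for all vectors near $v$. So finitely many detours suffice. Hence there are $\varepsilon,L>0$ such that the detour can always be chosen with
$$\chi_v(y)\le-\varepsilon\quad\text{and}\quad|\pi(y)|\le L$$
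at every interior vertex $y$. Put $R=L^2/(2\varepsilon)$.

**Step 3: pushing paths into a ball.** Take a path from $1$ to an element of $N$. Let $x$ be a vertex at which $|\pi|$ is largest, and suppose $|\pi(x)|>R$. Then $x$ is an interior vertex, with neighbours $xs$ and $xt$ on the path.

Put $v=\pi(x)/|\pi(x)|$. By maximality,
$$\chi_v(s)=\langle v,\pi(xs)\rangle-|\pi(x)|\le0,$$
and likewise $\chi_v(t)\le0$. Replace the segment $xs,x,xt$ by the translate under $x$ of a detour from Step 2. Each new vertex $xy$ satisfies
$$|\pi(xy)|^2\le|\pi(x)|^2-2\varepsilon|\pi(x)|+L^2<|\pi(x)|^2.$$
This lowers either the integer $\max|\pi|^2$ on the path or the number of times that maximum is attained. After finitely many such moves, $|\pi|\le R$ on the whole path.

**Step 4: generators.** The elements with $|\pi|\le R$ form finitely many cosets of $N$. Choose a representative of each, with $1$ representing $N$, and write $\bar x$ for the representative of $Nx$.

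By Step 3, any $w\in N$ is the endpoint of a path $1=x_0,\dots,x_\ell=w$ within these cosets. Writing $x_i=x_{i-1}s_i$ with $s_i\in S$, we get
$$w=\prod_{i=1}^{\ell}\bar x_{i-1}\,s_i\,\bar x_i^{-1}.$$
The factors lie in $N$ and belong to a finite set that does not depend on $w$. Hence $N$ is finitely generated. ∎
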